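\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\geom}{\mathbin{\dot\wedge}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sad}{Sad}
\DeclareMathOperator{\Leb}{Leb}

\title{{\bf Maximal entropy and saddle points for arbitrary birational surface maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
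\begin{abstract}
Toute application birationnelle d'une surface rationnelle, de degr\'e dynamique $\lambda>1$, poss\`ede une mesure m\'elangeante d'entropie maximale $\log\lambda$ vers laquelle s'\'equidistribuent ses points selles. Aucune condition d'\'energie ou d'int\'egrabilit\'e n'est n\'ecessaire.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Every birational map of a rational surface with dynamical degree $\lambda>1$ has a mixing measure of maximal entropy $\log\lambda$, towards which its saddle points equidistribute. No energy or integrability condition is needed.
\end{abstract}

Keywords: complex dynamics, birational maps, entropy, laminar currents, saddle points.

Classification: 32H50, 37F80, 32U40.

\section*{{\bf Introduction}}

Let $X$ be a smooth complex projective surface and $f:X\dashrightarrow X$ a birational map with dynamical degree $\lambda>1$. We write $I^+$ and $I^-$ for the finite indeterminacy sets of $f$ and $f^{-1}$. If $X$ is not rational, $f$ is birationally conjugate to an automorphism (see \cite{DF}) and the questions below are settled (see \cite{Ca} and \cite{LZ1}). We therefore assume that $X$ is rational.

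J.~Diller and C.~Favre showed that after finitely many blow-ups $f$ is \emph{algebraically stable}: the forward orbit of $I^-$ never meets $I^+$. It then has two Green currents $T^\pm$, with $f^*T^+=\lambda T^+$ and $f_*T^-=\lambda T^-$. We normalize them so that $\{T^+\}\cdot\{T^-\}=1$.

One expects these currents to intersect in a measure of maximal entropy which describes the saddle points. In this setting, that is the existence and equidistribution part of V.~Guedj's conjecture (see \cite{Gu}). The difficulty is that the orbit of $I^-$ may approach $I^+$ extremely fast. E.~Bedford and J.~Diller (see \cite{BD}) constructed $T^+\wedge T^-$ under the condition
\begin{equation}\label{BD}
\sum_{n\geq0}\lambda^{-n}\log\dist(f^n(I^-),I^+)>-\infty .
\end{equation}
R.~Dujardin (see \cite{Du3}) then defined, for every $f$, a geometric intersection $T^+\geom T^-$ by intersecting the discs of which the two currents are made. He proved that it has the expected ergodic properties \emph{provided it is not zero}. Under (\ref{BD}) he obtained both its non-vanishing and the equidistribution of saddle points, and he raised the problem of doing without (\ref{BD}).

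We solve this problem here. Let $\Sad_n$ be the set of saddle fixed points of $f^n$ whose orbit avoids $I^+\cup I^-$.

\begin{Thm}\label{main}
Let $f$ be an algebraically stable birational map of a rational surface, with $\lambda>1$.
\begin{enumerate}
\item $\mu=T^+\geom T^-$ is a probability measure. It is invariant, gives no mass to curves, is Bernoulli and has maximal entropy $\log\lambda$. It is hyperbolic in the following sense: at almost every point there are tangent vectors $e^u$, $e^s$ such that, along a set of integers of density one,
$$\liminf\frac1n\log\|Df^ne^u\|\geq\frac{\log\lambda}{2},\qquad \limsup\frac1n\log\|Df^ne^s\|\leq-\frac{\log\lambda}{2}.$$
\item We have
$$\lambda^{-n}\sum_{z\in\Sad_n}\delta_z\longrightarrow\mu .$$
In particular $\#\Sad_n\sim\lambda^n$. The same convergence holds for all isolated fixed points of $f^n$, counted with or without multiplicity.
\end{enumerate}
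\end{Thm}

\begin{Cor}
Every birational map of a smooth rational projective surface with $\lambda>1$, for instance every such plane Cremona transformation, has a Bernoulli measure of maximal entropy $\log\lambda$ towards which its saddle points equidistribute.
\end{Cor}

\begin{Rem}
The ergodic properties in point 1 follow from \cite{Du3} once $\mu\neq0$. The new statements are the non-vanishing of $\mu$, the value of its mass, and point 2.

Combined with a theorem of M.~Luo and Q.~Zhou (see \cite{LZ2}), point 2 shows that $\mu$ is the only possible measure of entropy $\log\lambda$ for which the logarithm of the distance to the indeterminacy and critical sets is integrable. We do not prove uniqueness among all invariant measures, and we do not claim that $\mu$ has this integrability.
\end{Rem}

Condition (\ref{BD}) can fail (see \cite{Fa1} and \cite{Bu}). It was weakened to a finite energy condition in \cite{DDG}, and M.~Jonsson and P.~Reschke proved it, on a suitable model, for maps defined over a number field (see \cite{JR}). For arbitrary $f$, periodic points are Zariski dense (see \cite{Xi}) and at most $\lambda^n+o(\lambda^n)$ of those of period $n$ are isolated (see \cite{DNT2}).

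Saddle points are usually produced from a hyperbolic measure by A.~Katok's Closing Lemma (see \cite{Ka} and \cite{BLS2}), which H.~De Th\'elin and F.~Nguyen Van Sang extended to meromorphic maps (see \cite{DTN}). Their theorem, like the criterion of \cite{LZ2}, starts from a measure which integrates the logarithm of the distance to the indeterminacy set. We have no such information on $\mu$. So we use \cite{DTN} only once, to obtain one horseshoe far from $I^\pm$, and the Closing Lemma for $\mu$ is replaced by a counting argument near this horseshoe.

The text is organized as follows. The first section recalls what we need on Green currents and describes the orbits of indeterminacy points. In the second we construct the horseshoe. In the third we show that $T^+$ and $T^-$ cross it, which gives $\mu\neq0$. The fourth shows that the mass of $\mu$ is at least $1$. In the fifth we construct the saddle points and complete the proofs.

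\section{{\bf Green currents and indeterminacy points}}

We fix a K\"ahler form $\omega$ with $\int\omega^2=1$. It defines the volume $\Vol$, the mass $\|S\|$ of a current, and areas, which are counted with multiplicity. The letter $C$ denotes constants, $\Dd_r\subset\Cc$ is the disc of radius $r$, and $\Dd=\Dd_1$. The restriction of $f^n$ to a smooth curve is always extended holomorphically across the indeterminacy points.

Until paragraph \ref{unstable}, $f$ is algebraically stable. So is $f^{-1}$, and the countable sets
$$I^+_\infty=\bigcup_{j\geq0}f^{-j}(I^+),\qquad I^-_\infty=\bigcup_{j\geq0}f^{j}(I^-)$$
are disjoint. A point outside $I_\infty^+$ has a well-defined forward orbit. The critical points of $f$ in $X\setminus I^+$ lie on curves contracted to points of $I^-$.

Let $X_0$ be the set of points whose two-sided orbit avoids $I^+\cup I^-$. Its complement is a countable union of curves and points. The map $f$ is a bijection of $X_0$ and a local biholomorphism at each of its points. Finally, $\Gamma_n\subset X\times X$ is the closure of the graph of $f^n$.

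\subsection{{\bf Green currents and their laminar structure}}

\begin{Thm}[\cite{DF}; \cite{DNT2}, Theorem 1.2 and \S3]\label{green}\leavevmode
\begin{enumerate}
\item On $H^{1,1}(X)$ we have $(f^n)^*=(f^*)^n$. The number $\lambda$ is a simple eigenvalue of $f^*$ and of $f_*$, and the other eigenvalues have modulus at most $1$. The currents $T^\pm$ give no mass to curves.
\item $\lambda^{-n}[\Gamma_n]$ converges to $T^+\otimes T^-$.
\item The intersection of $\Gamma_n$ with the diagonal has at most $\lambda^n+o(\lambda^n)$ isolated points, counted with multiplicity.
\end{enumerate}
\end{Thm}

A current is \emph{uniformly laminar} if it is locally an integral of disjoint holomorphic graphs. A disc is \emph{subordinate} to $T$ if it lies in a leaf of the support of a uniformly laminar current $S\leq T$ defined on some open set. A \emph{flow box} for $T$ is a compact family of disjoint graphs in a bidisc, called plaques, all subordinate to $T$. We identify it with the union of its plaques.

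\begin{Thm}[Dujardin]\label{duj}
Let $T$ be $T^+$ or $T^-$.
\begin{enumerate}
\item Two discs subordinate to $T$ have no isolated intersection point. If $R$ is a flow box for $T$, then $\mathbf 1_RT=\int[\Delta]\,dm(\Delta)$ for a non-atomic measure $m$ on the set of plaques, called the transverse measure.
\item Let $S$ be a positive closed current with continuous potentials on an open set. If $T\wedge S\neq0$, then $T'\wedge S\neq0$ for a uniformly laminar current $T'\leq T$ defined on a smaller open set.
\item In a flow box for $T^\pm$, outside a set of plaques of arbitrarily small transverse measure, the area of $f^{\pm n}(\Delta)$ is at most $Cn^2\lambda^{-n}$ for all $n\geq1$.
\item There is a finite measure $\mu=T^+\geom T^-$, carried by countably many intersections of transverse flow boxes for $T^+$ and $T^-$, which is equal on any such intersection to the product of the transverse measures. If $\mu\neq0$, then $\mu/\|\mu\|$ has all the properties listed in point 1 of Theorem \ref{main}.
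\end{enumerate}
\end{Thm}

For point 1 see \cite{Du2} and \S2 of \cite{Du3}. For point 2 see \cite{Du1} and Theorem 1.1 of \cite{Du4}. Points 3 and 4 are Lemma 3.2, \S4.1 and Theorem 1 of \cite{Du3}.

We will also use two classical facts. A holomorphic map on $\Dd$ with small area $a$ sends $\Dd_{1/2}$ to a set of diameter $O(\sqrt a)$ (see \cite{BrD}). If a disc is tangent at a point to a leaf of a lamination of a surface, without lying in that leaf, then near this point it meets all nearby leaves, and does so transversally (Lemma 6.4 of \cite{BLS1}). In particular such tangencies are isolated.

\subsection{{\bf Orbits of the indeterminacy points}}

\begin{Lem}\label{orbit}
Let $a\in I^-$. Either the orbit of $a$ falls into an attracting cycle, or $\ord_a\Jac f^n=O(n)$.
\end{Lem}

\begin{proof}
If $f^j(a)$ is critical for only finitely many $j$, the order is bounded. Otherwise the orbit returns infinitely often to $I^-$, so it falls into a cycle which contains a critical point. Let $b=f^s(a)$ belong to this cycle and let $h$ be the return map, in coordinates centered at $b$. Then $\Jac h(b)=0$. If $Dh(b)$ is nilpotent, the cycle is attracting.

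If not, there is a linear form $l\neq0$ with $l\circ Dh(b)=tl$ and $t\neq0$. Put $x=l\circ h$, so that $dx(b)\neq0$. Every branch at $b$ of the critical curve of $h$ is contracted to $b$. Hence this curve is $\{x=0\}$, and $\Jac h$ is $x^e$ times a unit. The function $x\circ h$ vanishes on $\{x=0\}$ and has differential $t\,dx$ at $b$, so it is $x$ times a unit. Therefore $\Jac h^n$ is $x^{en}$ times a unit. Composing with $f^s$ gives the result, since the order is non-decreasing in $n$.
\end{proof}

The first point of the next lemma is a form of an inequality of Favre (see \cite{Fa2}). We write $\nu(S,z)$ for Lelong numbers. If a birational map $\pi$ is holomorphic at the generic point of a curve $E$, we put $A(\pi,E)=1+\ord_E\Jac\pi$.

\begin{Lem}\label{skoda}
Let $h$ be a birational map of surfaces, holomorphic at $z$, and let $k=\ord_z\Jac h$.
\begin{enumerate}
\item For every positive closed current $S$, we have $\nu(h^*S,z)\leq2(1+k)\,\nu(S,h(z))$.
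\item If $\pi$ sends a generic point of $E$ to $z$, then $A(\pi,E)\leq A(h\circ\pi,E)\leq(1+k)A(\pi,E)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $g$ be plurisubharmonic in dimension two, with Lelong number $\nu$ at a point. By Skoda's theorem, $e^{-2cg}$ is integrable near this point if $c\nu<1$, and is not if $c\nu\geq2$. In particular $|\Jac h|^{-2s}$ is integrable near $z$ when $sk<1$. Changing variables by $\pi$ gives $s\ord_E((\Jac h)\circ\pi)<A(\pi,E)$, hence point 2.

Now let $g$ be a potential of $S$ and let $c\,\nu(S,h(z))<1$. Then $e^{-2cg\circ h}|\Jac h|^2$ is integrable near $z$. By H\"older's inequality, so is $e^{-2c'g\circ h}$ with $c'=cs/(1+s)$. This gives point 1.
\end{proof}

\section{{\bf Construction of a horseshoe}}

\subsection{{\bf Setting and statement}}

A \emph{box} is a bidisc $Q=\{|x|<1,|y|<1\}$ which is relatively compact in a chart. We put $Q_r=\{|x|<r,|y|<r\}$. A \emph{vertical disc} is a holomorphic graph $x=g(y)$ over $\Dd$ with $|g|\leq1/10$, and \emph{horizontal discs} are defined symmetrically. A vertical disc and a horizontal disc meet at exactly one point, transversally.

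A \emph{branch} of length $n$ is a holomorphic map $w=(\xi,\eta):\Dd^2\to\Dd_{1/10}^2$ such that
$$f^n(\xi(y,x),y)=(x,\eta(y,x))\qquad\text{for all }(y,x)\in\Dd^2,$$
along an orbit which avoids $I^+\cup I^-$. The initial points of these orbits form the vertical strip $V_w$, and their final points form the horizontal strip $H_w$. By the Schwarz lemma, branches can be concatenated. Likewise, $w^{-1}(V)=V_w\cap f^{-n}(V)$ is a vertical disc if $V$ is one, and $w(D)=f^n(D\cap V_w)$ is a horizontal disc if $D$ is one.

\begin{Thm}\label{horse}
There is a saddle periodic point with the following property. In arbitrarily small boxes $Q$ centered at this point, there are two branches $v_0$, $v_1$ of the same length $m$ such that:
\begin{enumerate}
\item the closures of $V_{v_0}$ and $V_{v_1}$ are disjoint, and $f^m$ is a biholomorphism near their union;
\item $V_{v_0}$ contains the center, and on $V_{v_0}$ we have
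$$f^m(x,y)=\big(\alpha x(1+O(xy)),\ \beta y(1+O(xy))\big).$$
\end{enumerate}
\end{Thm}

To prove it, we iterate a curve and remove at each step the part which comes close to $I^\pm$. We must show that the area of what remains still grows exponentially. A plain cut-off gives no control on the area created near the curves $f(I^+)$. We will recover this control by making the weights subharmonic near $I^+$.

\subsection{{\bf Weights on a curve}}

Choose a smooth hyperplane section $L$ disjoint from $I^+_\infty$, and let $\varphi_n$ be the restriction of $f^n$ to $L$. Its image misses $I^+$. Its area $d_n=(f^n)^*\{\omega\}\cdot L$ is positive and equivalent to $c\lambda^n$ with $c>0$.

Choose disjoint coordinate balls $\{|z|<1/2\}$ around the points of $I^+\cup I^-$. Let $W_r$ be the union of the balls $\{|z|<r\}$, and put $W=W_{1/4}$ and $U_n=\varphi_n^{-1}(W)$. For $\rho\in W^{1,2}(L)$, let $e(\rho)=\int_Ld\rho\wedge d^c\rho$.

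\begin{Lem}\label{hardy}
Let $\rho\in W^{1,2}(L)$ be bounded. The following holds, with constants independent of $n$ and $\rho$.
\begin{enumerate}
\item If $\rho=0$ outside $U_n$, then $\int\rho^2\varphi_n^*\omega\leq Ce(\rho)$.
\item For small $\delta$ there is a smooth function $\chi_\delta:X\to[0,1]$, equal to $0$ on $W_\delta$ and to $1$ outside $W$, such that
$$e\big((\chi_\delta\circ\varphi_n)\rho\big)^{1/2}\leq(1+\epsilon_\delta)\,e(\rho)^{1/2}+\epsilon_\delta\Big(\int\rho^2\varphi_n^*\omega\Big)^{1/2},$$
where $\epsilon_\delta\to0$ as $\delta\to0$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use the Donnelly--Fefferman trick (see \cite{DoF}). Let $s$ be smooth on $W_{1/2}$ with $ds\wedge d^cs\leq dd^cs$, and let $\rho$ vanish outside $U_n$. Put $J=\int\rho^2\varphi_n^*dd^cs$. Stokes' formula and the Cauchy--Schwarz inequality give
$$J=-2\int\rho\,d\rho\wedge\varphi_n^*d^cs\leq2\,e(\rho)^{1/2}J^{1/2},$$
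so $J\leq4e(\rho)$. The choice $s=|z|^2$ proves point 1.

For point 2, let $\zeta$ be a fixed cut-off function supported in $W$ and equal to $1$ on $W_{1/8}$. Apply the inequality to $(\zeta\circ\varphi_n)\rho$ and to $s_t=-\log(-\log(|z|^2+t))$, and let $t\to0$. We obtain
$$\int_{\varphi_n^{-1}(W_{1/8})}\rho^2\,\varphi_n^*(ds_0\wedge d^cs_0)\leq C\Big(e(\rho)+\int\rho^2\varphi_n^*\omega\Big).$$
Take $\chi_\delta=\Theta(-s_0/K)$, where $2K=\log\log\delta^{-2}$ and $\Theta$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $d\chi_\delta\wedge d^c\chi_\delta\leq CK^{-2}ds_0\wedge d^cs_0$, and point 2 follows with $\epsilon_\delta=C/K$.
\end{proof}

Fix $\delta$. We define weights $\rho_n\in W^{1,2}(L)$ by induction, starting from $\rho_0=1$. The weight $\rho_{n+1}$ minimizes $e(\rho)$ among the functions $0\leq\rho\leq1$ such that, almost everywhere,
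$$\rho=\rho_n\ \text{ outside }U_n,\qquad\rho=0\ \text{ on }\bigcup_{j\leq n}\varphi_j^{-1}(W_\delta).$$
This class is weakly closed and contains $(\chi_\delta\circ\varphi_n)\rho_n$, so a minimizer exists. Put
$$S_n=(\varphi_n)_*(\rho_n^2[L]),\qquad a_n=\|S_n\|,\qquad e_n=e(\rho_n).$$
The mass of $dS_n$ is at most $C\sqrt{a_ne_n}$. By Lemma \ref{hardy},
\begin{equation}\label{rec}
\sqrt{e_{n+1}}\leq(1+\epsilon_\delta)\sqrt{e_n}+\epsilon_\delta\sqrt{a_n},\qquad\int(\rho_{n+1}-\rho_n)^2\varphi_n^*\omega\leq C(e_n+e_{n+1}).
\end{equation}

Write $f=\pi_2\circ\pi_1^{-1}$, where $\pi_1:\widehat X\to X$ is a composition of blow-ups over $I^+$ and $\pi_2$ is a morphism. Let $\widehat\varphi_n=\pi_1^{-1}\circ\varphi_n$ and $\widehat S_n=(\widehat\varphi_n)_*(\rho_{n+1}^2[L])$, so that $(\pi_2)_*\widehat S_n=S_{n+1}$.

For each irreducible exceptional curve $E$ of $\pi_1$, choose a function $u_E\leq0$ with compact support in $\pi_1^{-1}(W)$ such that $\beta_E=[E]-dd^cu_E$ is smooth. It suffices to cut off the logarithm of the norm of a section defining $E$.

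\begin{Lem}\label{nef}
We have $\langle\widehat S_n,\beta_E\rangle\geq0$ for every $E$, and $\|\widehat S_n\|\leq C(a_n+e_n+e_{n+1})$ with $C$ independent of $n$ and $\delta$.
\end{Lem}

\begin{proof}
Let $\zeta\geq0$ be a test function on $U_n$. For $t>0$, the function $\max(\rho_{n+1}-t\zeta,0)$ is a competitor, so $e(\rho_{n+1})\leq e(\rho_{n+1}-t\zeta)$. Letting $t\to0$ shows that $\rho_{n+1}$ is subharmonic on $U_n$, and then so is $\rho_{n+1}^2$. The image of $\widehat\varphi_n$ misses $E$. Hence $-u_E\circ\widehat\varphi_n$ is a non-negative test function on $U_n$, and
$$\langle\widehat S_n,\beta_E\rangle=\int\rho_{n+1}^2\,dd^c(-u_E\circ\widehat\varphi_n)\geq0 .$$

The surface $\widehat X$ has a K\"ahler form $\pi_1^*\omega-\sum c_E\beta_E+dd^cg$ with $c_E>0$ and $g$ smooth. Evaluate $\widehat S_n$ on it and integrate the last term by parts. This gives
$$\|\widehat S_n\|\leq\int\rho_{n+1}^2\varphi_n^*\omega+C\big(\|\widehat S_n\|\,e_{n+1}\big)^{1/2},$$
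and we conclude with (\ref{rec}).
\end{proof}

\subsection{{\bf Growth of the weighted area}}

Fix $1<\kappa<\lambda$, and $n_0$ such that $d_{n+1}>\kappa d_n$ for $n\geq n_0$.

\begin{Pro}\label{growth}
If $\delta$ is small enough, then $a_{n+1}\geq\kappa a_n>0$ for all $n\geq n_0$.
\end{Pro}

\begin{proof}
Fix $n$ and let $\delta\to0$. By (\ref{rec}) and induction, $e_n\to0$ and $\rho_n\to1$ in measure. Thus $a_n\to d_n$.

Suppose that the proposition fails along a sequence $\delta\to0$. Let $N=N(\delta)\geq n_0$ be the first index with $a_{N+1}<\kappa a_N$. By what precedes, $N\to\infty$. For $n_0\leq n<N$, the ratio $t_n=\sqrt{e_n/a_n}$ satisfies
$$t_{n+1}\leq\kappa^{-1/2}\big((1+\epsilon_\delta)t_n+\epsilon_\delta\big).$$
Hence $t_n\to0$ uniformly for $n_0\leq n\leq N$. With (\ref{rec}), this gives $e_{N+j}=o(a_N)$ for each $j\leq1$.

After extraction, $S_{N+j}/a_N$ therefore converges for each $j\leq1$ to a positive \emph{closed} current $\Sigma_j$, with
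\begin{equation}\label{masses}
\|\Sigma_0\|=1,\qquad\|\Sigma_j\|\leq\kappa^j\quad\text{for }j\leq1.
\end{equation}
By Lemma \ref{nef} and (\ref{rec}), we may also assume that $\widehat S_{N+j}/a_N$ converges for each $j\leq0$ to a positive closed current $\widehat\Sigma_j$, with
$$(\pi_1)_*\widehat\Sigma_j=\Sigma_j,\qquad(\pi_2)_*\widehat\Sigma_j=\Sigma_{j+1},\qquad\{\widehat\Sigma_j\}\cdot E\geq0\ \text{ for all }E.$$
The difference $\widehat\Sigma_j-\pi_1^*\Sigma_j$ is a real combination of the curves $E$, and its intersection number with each of them is non-negative. Their intersection matrix is negative definite, so its coefficients are non-positive. Thus
\begin{equation}\label{dom}
\widehat\Sigma_j\leq\pi_1^*\Sigma_j\qquad\text{and}\qquad\Sigma_{j+1}\leq f_*\Sigma_j .
\end{equation}

We claim that $\nu(\Sigma_j,q)=0$ for all $q\in I^+$. Apply Lemma \ref{orbit} to $f^{-1}$. In its first case, $q$ has a neighborhood whose images under $f^{-n}$ shrink to a cycle contained in $I^+_\infty$. This cycle misses $L$. So the neighborhood misses $\varphi_n(L)$ for large $n$, and $\Sigma_j$ vanishes there. In the second case, (\ref{dom}) gives $\Sigma_j\leq(f^{-l})^*\Sigma_{j-l}$ near $q$. By Lemma \ref{skoda} and (\ref{masses}), $\nu(\Sigma_j,q)\leq Cl\kappa^{j-l}$ for all $l\geq1$. This proves the claim.

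It follows that $\pi_1^*\Sigma_j$ has no mass on the curves $E$. Since $\widehat\Sigma_j\geq0$, equality holds in (\ref{dom}). In particular $\{\Sigma_0\}=(f_*)^l\{\Sigma_{-l}\}$ for all $l$. By (\ref{masses}) and point 1 of Theorem \ref{green}, $\{\Sigma_0\}$ lies in the eigenspace of $\lambda$. Hence $\|\Sigma_1\|=\lambda>\kappa$, which contradicts (\ref{masses}).
\end{proof}

\subsection{{\bf Proof of Theorem \ref{horse}}}

Fix $\delta$ as in Proposition \ref{growth}. Let $\Omega_n$ be the set of $z\in L$ with $f^j(z)\notin W_\delta$ for $0\leq j<n$. The area of $f^n(\Omega_n)$ is at least $a_n\geq c\kappa^n$.

Outside $W_{\delta/2}$, all derivatives of $f$ are bounded. Yomdin's local estimate (see \cite{Yo}) therefore gives $\epsilon>0$ with the following property: for $z\in\Omega_n$, the image under $f^n$ of the part of $L$ lying in the Bowen ball $B_n(z,\epsilon)$ has area at most $C\kappa^{n/2}$. So $\Omega_n$ contains an $(n,\epsilon)$-separated set with at least $c'\kappa^{n/2}$ points.

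Misiurewicz's construction (see \S4.5 of \cite{KH}) then yields an invariant measure of positive entropy on the compact set $X\setminus W_\delta$, and we may take it ergodic. The map $f$ is a biholomorphism near its support. By Ruelle's inequality for $f$ and $f^{-1}$, the measure has one positive and one negative exponent. By Katok's theorem, in the form of Theorem 1 of \cite{DTN} and the remark after it, every neighborhood of its support contains a horseshoe. In particular there is a saddle point with a transverse homoclinic point, both in $X_0$.

Choose coordinates in which the local invariant manifolds of the saddle are the axes and the return map is linear on each axis. The first component of this map is $\alpha_0x(1+c(y)+O(xy))$ with $c(0)=0$. If $\beta_0$ is the stable multiplier, replacing $x$ by $x\prod_{j\geq0}(1+c(\beta_0^jy))$ removes the term $c(y)$. We treat the second component symmetrically, and rescale.

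Smale's construction now gives the two branches. For a large multiple $m$ of the period, $v_0$ follows the saddle and $v_1$ follows the homoclinic orbit. \qed

\medskip

From now on $Q$, $v_0$ and $v_1$ are fixed. We choose two rational functions which are local coordinates at the saddle. We take $Q$ so small that the Taylor series of $x$ and $y$ in these functions converge on a polydisc containing $\overline Q$.

\section{{\bf The Green currents cross the horseshoe}}

The goal of this section is the following result.

\begin{Thm}\label{cross}
There are a flow box $R^+$ for $T^+$ made of vertical discs, and a flow box $R^-$ for $T^-$ made of horizontal discs, whose transverse measures $m^+$ and $m^-$ are non-zero. In particular $\mu\neq0$.
\end{Thm}

The area of the unstable discs of the horseshoe grows exponentially under iteration. We will see that this forces it to grow like $\lambda^n$.

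\subsection{{\bf Volume estimates}}

Let $u\leq0$ be a function which is smooth outside $I^+$ and equal to $\log|z|$ near each point of $I^+$. Thus $dd^cu\geq-C\omega$. The method of the next lemma is the usual one for volume estimates (see for instance \cite{FJ}).

\begin{Lem}\label{vol}
For every $\epsilon>0$ there is a constant $C$ such that, for all $n$ and all $t\geq C$,
$$\Vol\{u\circ f^n<-t\}\leq\exp\big(1-te^{-\epsilon n}/C\big).$$
\end{Lem}

\begin{proof}
Choose an open set $\mathcal T$ with $f(\mathcal T)\subset\mathcal T$ and $\overline{\mathcal T}\cap I^+=\emptyset$, which contains the points of $I^-$ whose orbit falls into an attracting cycle. For $N\geq1$, let $X_N$ be the set of $z\in X_0$ with $f^j(z)\notin\mathcal T$ for $0\leq j\leq N$.

Take a birational morphism $p_0:Y\to X$ such that the maps $p_j=f^j\circ p_0$ are morphisms for $j\leq N$, and such that their exceptional curves have normal crossings. Let $E\subset Y$ be an irreducible curve which meets the closure of $p_0^{-1}(X_N)$, and put $A_j=A(p_j,E)$. We claim that
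\begin{equation}\label{disc}
A_N\leq C_0N\,A_0,\qquad\text{with $C_0$ independent of $N$ and $E$.}
\end{equation}

We use point 2 of Lemma \ref{skoda}. If $p_j(E)$ is not a point of $I^-$, then $A_j\leq A_{j-1}$, because $p_{j-1}=f^{-1}\circ p_j$. So we may assume that there is a first $j\geq1$ for which $p_j(E)$ is a point $a\in I^-$. Factoring through $\widehat X$, we get
$$A_j\leq C\,A(\pi_1^{-1}\circ p_{j-1},E)\leq CA_{j-1}\leq CA_0 .$$
By the choice of $E$ we have $a\notin\mathcal T$. Lemma \ref{orbit} then gives $A_N\leq(1+\ord_a\Jac f^{N-j})A_j\leq CNA_j$. This proves (\ref{disc}).

Let $J_N$ be the real Jacobian of $f^N$ and let $s=1/(C_0N)$. On $Y$, the density of $J_N^{-s}\omega^2$ has order $2(A_0-1)-2s(A_N-A_0)>-2$ along each of these curves. Hence $J_N^{-s}$ is integrable on $X_N$. By H\"older's inequality,
$$\Vol(f^N(B))\geq c_N\Vol(B)^{1+C_0N}\qquad\text{for every Borel set }B\subset X_N .$$

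Choose $N$ with $1+C_0N\leq e^{\epsilon N}$. Let $B=X_0\cap\{u\circ f^n<-t\}$, where $t$ is so large that $\{u<-t\}$ misses $\mathcal T$ and has volume at most $e^{-t}$. Since $f(\mathcal T)\subset\mathcal T$, the sets $B,f(B),\dots,f^n(B)$ all miss $\mathcal T$. We iterate the last inequality, using its case $N=1$ for the remaining steps. This gives
$$t\leq1-\log\Vol(f^n(B))\leq Ce^{\epsilon n}\big(1-\log\Vol(B)\big),$$
which is the assertion.
\end{proof}

We pass from volume to singular measures by an interpolation, as in \cite{DNS}.

\begin{Lem}\label{prox}
Let $S=dd^cv$ be a positive closed current on $Q$ with $v$ locally H\"older, and let $\zeta\geq0$ be a test function on $Q$. For every $\epsilon>0$,
$$\int\zeta\,|u\circ f^n|\,S\wedge\omega=O(e^{\epsilon n}).$$
\end{Lem}

\begin{proof}
Put $t=e^{\epsilon n}$ and $g=(\max(u,-t)-u)\circ f^n$, so that $|u\circ f^n|\leq t+g$. By Lemma \ref{vol}, applied with $\epsilon/2$, the norm $\|g\|_{L^1}$ decays faster than any exponential.

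The function $g$ is the difference of two functions whose $dd^c$ is at least $-C(f^n)^*\omega$. Its Laplacian therefore has mass $O(\lambda^n)$. The same bound follows for its gradient, and then for the Laplacian of $\zeta g$.

Let $v_r$ be the regularization of $v$ at scale $r$, and let $\tau$ be its H\"older exponent. Writing $v=v_r+(v-v_r)$ and integrating by parts in the second term, we get
$$\int\zeta g\,S\wedge\omega\leq Cr^{-2}\|g\|_{L^1}+Cr^\tau\lambda^n .$$
For $r=\lambda^{-n/\tau}$, the right-hand side is bounded.
\end{proof}

\subsection{{\bf Proof of Theorem \ref{cross}}}

By symmetry, it is enough to treat $T^+$.

A sequence $\sigma=(\sigma_1,\sigma_2,\dots)$ in $\{v_0,v_1\}$ determines a horizontal disc $D_\sigma=\{y=g_\sigma(x)\}$, namely the limit of $\sigma_1(\cdots\sigma_j(D))$ for any horizontal disc $D$. Let $S=\int[D_\sigma]\,d\sigma$, where $d\sigma$ is the uniform Bernoulli measure.

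The map $f^{-m}$ is Lipschitz on the union of the two closed horizontal strips, which are disjoint. So two discs whose sequences first differ at index $j$ are at distance at least $C^{-j}$. On each vertical line, the trace of $S$ thus gives mass $O(r^\tau)$ to discs of radius $r$, for some $\tau>0$. Consequently the potential
$$v(x,y)=\int\log|y-g_\sigma(x)|\,d\sigma$$
of $S$ is locally H\"older. Fix a test function $\chi\geq0$ on $Q$ which is equal to $1$ on $Q_{1/2}$.

\begin{Lem}\label{pos}
We have $\int\chi\,S\wedge T^+>0$.
\end{Lem}

\begin{proof}
Choose smooth closed forms $\theta_1=\omega,\theta_2,\dots$ whose classes form a basis of $H^{1,1}(X,\mathbb R)$. Write
$$f^*\theta_i=\sum_jM_{ij}\theta_j+dd^c\gamma_i .$$
The functions $\gamma_i$ are smooth outside $I^+$ and have logarithmic poles on $\widehat X$, so $|\gamma_i|\leq C(1+|u|)$. By algebraic stability,
$$(f^{n+1})^*\theta_i=\sum_jM_{ij}(f^n)^*\theta_j+dd^c(\gamma_i\circ f^n).$$

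Let $Z_n$ be the vector with coordinates $\int\chi\,S\wedge(f^n)^*\theta_i$. The coordinates of $Z_{n+1}-MZ_n$ are the integrals $\int(\gamma_i\circ f^n)\,dd^c\chi\wedge S$. By Lemma \ref{prox}, they are $O(e^{\epsilon n})$ for every $\epsilon>0$. By point 1 of Theorem \ref{green}, there is then a vector $Z$ such that
$$Z_n=\lambda^nZ+O(e^{\epsilon n})\qquad\text{for every }\epsilon>0 .$$

Each $D_\sigma\cap Q_{1/2}$ contains $2^j$ disjoint discs which $f^{jm}$ maps onto horizontal discs. So the first coordinate of $Z_{jm}$ is at least $c2^j$, and the first coordinate of $Z$ cannot vanish. Finally, $\lambda^{-n}(f^n)^*\omega$ converges to $\|T^-\|\,T^+$ and $v$ is continuous. This coordinate is therefore $\|T^-\|\int\chi\,S\wedge T^+$.
\end{proof}

By point 2 of Theorem \ref{duj}, there is a uniformly laminar current $T'\leq T^+$ with a plaque $\Delta$ on which $v$ is not harmonic. Now $v$ is pluriharmonic outside $\supp S$. It is also harmonic along each $D_\sigma$, because these discs are disjoint. So $\Delta$ meets $\supp S$ without lying in a leaf, and therefore meets some $D_\sigma$ transversally.

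We pull $\Delta$ back by $\sigma_1,\dots,\sigma_j$. By the inclination lemma, for large $j$ the result contains a vertical disc, and the same is true for the plaques of $T'$ close to $\Delta$. Since $f^*T^+=\lambda T^+$, these vertical discs give a flow box for $T^+$ with non-zero transverse measure.

With $R^-$ constructed in the same way, we have $\mu(R^+\cap R^-)=\|m^+\|\,\|m^-\|>0$. \qed

\section{{\bf The mass of the geometric intersection}}

Put $R=R^+\cap R^-$. By Theorems \ref{duj} and \ref{cross}, the measure $\mu/\|\mu\|$ is mixing. So $\mu(R\cap f^n(R))$ tends to $\mu(R)^2/\|\mu\|$.

For a plaque $\Delta$, let $\Delta_{1/2}$ be its part over $\Dd_{1/2}$. By point 3 of Theorem \ref{duj}, we may shrink $R^\pm$ so that every plaque meets $X_0$ and so that, for a sequence $\epsilon_n\to0$,
\begin{equation}\label{contr}
\diam f^n(V_{1/2})\leq\epsilon_n,\qquad\diam f^{-n}(D_{1/2})\leq\epsilon_n\qquad(V\in R^+,\ D\in R^-).
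\end{equation}

\begin{Pro}\label{mass}
We have $\lim\mu(R\cap f^n(R))\leq\mu(R)^2$. In other words, $\|\mu\|\geq1$.
\end{Pro}

Each return to $R$ gives a small piece of a horizontal plaque which $f^n$ maps onto a disc of fixed size. We slide these pieces along $R^+$ onto the lines $L_a=\{y=a\}$, where Theorem \ref{green} counts them. The pieces remain disjoint and of controlled shape because the holonomy is quasiconformal.

\subsection{{\bf Transport of the returns}}

Let $n$ be large. For $D'\in R^-$, let $\Sigma_n(D')$ be the set of $V'\in R^+$ such that the point $V'\cap D'$ belongs to $f^n(R\cap X_0)$. Let $G_n$ be the set of $D'$ with $m^+(\Sigma_n(D'))>0$. Then
\begin{equation}\label{ret}
\mu(R\cap f^n(R))=\int_{G_n}m^+(\Sigma_n(D'))\,dm^-(D').
\end{equation}

Let $D'\in G_n$. By point 1 of Theorem \ref{duj}, (\ref{contr}) and analytic continuation, $f^{-n}$ maps $D'_{1/2}$ into a plaque $p(D')$ of $R^-$. As $f$ is injective on $X_0$, this map is injective, and different plaques $D'$ have disjoint images. The relation $f_*T^-=\lambda T^-$ shows that $p$ locally multiplies $m^-$ by $\lambda^n$. So for every measurable function $F\geq0$,
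\begin{equation}\label{chg}
\int_{G_n}F\,dm^-=\lambda^{-n}\int\sum_{p(D')=D}F(D')\,dm^-(D).
\end{equation}

Let $da$ be a smooth probability measure with compact support in $\Dd_{1/10}$. We discard the countably many $a$ for which $L_a$ meets $I^+_\infty$. For a plaque $D=\{y=g(x)\}$, consider the graphs
$$y=sg(x)+(1-s)a,\qquad|s|<2 .$$
Each of them meets each $V\in R^+$ exactly once, and the abscissas of these intersection points form a holomorphic motion with parameter $s$. By Slodkowski's theorem (see \cite{Sl}), it extends to a motion of $\Cc$.

We obtain a $3$-quasiconformal homeomorphism $h_{D,a}$ of $\Cc$ which sends the abscissa of $V\cap D$ to that of $V\cap L_a$, for all $V\in R^+$. We choose it measurably in $(D,a)$. The maps $h_{D,a}$ are locally equicontinuous, since they are normalized by two fixed plaques of $R^+$.

We parametrize horizontal discs by $x$. For $D'\in G_n$, put
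$$\Delta(D',a)=h_{p(D'),a}\big(f^{-n}(D'_{1/2})\big)\subset L_a .$$
These topological discs meet $R^+$, and their diameters tend to $0$ uniformly. For fixed $a$ and $p(D')$, they are pairwise disjoint.

Let $\psi:\Dd\to\Delta(D',a)$ be a Riemann map which sends $0$ to the image of the center of $D'$. We define
$$\Phi=f^n\circ\psi:\Dd\to X,\qquad q=\psi^{-1}\circ h_{p(D'),a}\circ f^{-n}:\Dd_{1/2}\to\Dd .$$
The map $\Phi$ is holomorphic, and $q$ is a $3$-quasiconformal homeomorphism with $q(0)=0$. If $V'\in\Sigma_n(D')$ and $z'=V'\cap D'$, then $f^{-n}(z')$ and $\psi(q(z'))$ lie on the same disc $V_{1/2}$ with $V\in R^+$. By (\ref{contr}),
\begin{equation}\label{near}
\dist\big(\Phi(q(z')),z'\big)\leq\epsilon_n .
\end{equation}

\begin{Lem}\label{upper}
For every continuous positive $(1,1)$-form $\Psi$ on $X$,
$$\limsup_{n\to\infty}\int\!\!\int_{G_n}\Big(\int_\Dd\Phi^*\Psi\Big)\,dm^-(D')\,da\leq\mu(R)\,\langle T^-,\Psi\rangle .$$
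\end{Lem}

\begin{proof}
The form $\Xi=\int[L_a]\,da$ is smooth on $Q$. Let $\chi\geq0$ be a test function on $Q$ which is equal to $1$ near the compact set $R^+\cap\supp\Xi$. By (\ref{chg}) and disjointness, for large $n$ the integral is at most
$$\|m^-\|\,\lambda^{-n}\int\chi\,\Xi\wedge(f^n)^*\Psi .$$
By Theorem \ref{green}, this converges to $\|m^-\|\langle T^+,\chi\Xi\rangle\langle T^-,\Psi\rangle$. When $\chi$ decreases to the indicator function of $R^+\cap\supp\Xi$, the factor $\langle T^+,\chi\Xi\rangle$ tends to $\|m^+\|$.
\end{proof}

\subsection{{\bf Proof of Proposition \ref{mass}}}

Fix a large number $K$. Consider the space of quadruples $(D',\sigma,q,\Phi)$ in which $D'\in R^-$, $\sigma$ is a positive measure with $\sigma\leq m^+$, $q:\Dd_{1/2}\to\Dd$ is a $3$-quasiconformal homeomorphism fixing $0$, and $\Phi:\Dd\to X$ is a holomorphic map of area at most $K$. We use weak convergence for $\sigma$, uniform convergence for $q$, and convergence in measure for $\Phi$.

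A sequence of discs of bounded area has a subsequence which converges, locally uniformly outside a finite set, to a holomorphic disc. So this space is compact, and $\int\Phi^*\Psi$ is lower semicontinuous on it when $\Psi\geq0$.

To each pair $(D',a)$ with $D'\in G_n$ we attach the maps $q$ and $\Phi$ above, and the restriction $\sigma$ of $m^+$ to $\Sigma_n(D')$. We discard the pairs for which the area of $\Phi$ exceeds $K$. By Lemma \ref{upper}, they have measure at most $C/K$. Let $P_n$ be the image of what remains of $m^-\otimes da$, and let $P$ be a limit point of $(P_n)$. By (\ref{ret}) and Lemma \ref{upper},
\begin{equation}\label{two}
\int\|\sigma\|\,dP\geq\lim\mu(R\cap f^n(R))-\frac CK,\qquad\int\Phi_*[\Dd]\,dP\leq\mu(R)\,T^- .
\end{equation}

Take a quadruple in the support of $P$, and let $Z$ be the set of points $V'\cap D'$ with $V'\in\supp\sigma$. It has no isolated point, since $m^+$ has no atom. Passing to the limit in (\ref{near}), we get $\Phi(q(z'))=z'$ for all but finitely many $z'\in Z$, hence for all of them by continuity.

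By the principle of isolated zeros, $\Phi$ maps a neighborhood of each $q(z')$ into $D'$. It is not constant there, so its image contains a neighborhood of $Z$ in $D'$.

Let $S_r$ be the smooth form obtained by averaging the translates of $\mathbf 1_{R^+}T^+$ by vectors $(t,0)$, with respect to a smooth probability measure on $\{|t|<r\}$. What we have just shown gives
$$\liminf_{r\to0}\int_\Dd\Phi^*(\mathbf 1_{R^-}S_r)\geq m^+(\supp\sigma)\geq\|\sigma\| .$$
On the other hand, $\langle T^-,\mathbf 1_{R^-}S_r\rangle=\|m^-\|\,\|m^+\|=\mu(R)$ for small $r$. Fatou's lemma and the second inequality of (\ref{two}) yield $\int\|\sigma\|\,dP\leq\mu(R)^2$. We conclude by letting $K\to\infty$ in the first one. \qed

\section{{\bf Equidistribution of the saddle points}}

A piece of $\Gamma_n$ close to a product $V\times D$ of plaques should give a saddle point. Pieces of $\Gamma_n$ are easy to find over a generic small bidisc, but the horseshoe is not in generic position. We will find projections of degree $O(M)$ for which exponentially many strips of the horseshoe lie over disjoint discs. The ramification of $\Gamma_n$ is then negligible over some pair of strips.

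\subsection{{\bf Straightening the strips}}

\begin{Lem}\label{strips}
There is a very ample divisor $H$ with the following property. For every large integer $M$, there are $k\geq e^{M/C}$ branches $w_1,\dots,w_k$ of the same length $\ell$, two families $(a_i)$ and $(b_i)$ in $\Cc$, each made of $k$ points at mutual distances at least $4$, and two rational functions $P$, $P'$ which are holomorphic near $\overline Q$, such that:
\begin{enumerate}
\item $\sup_{H_{w_i}}|P-a_i|$ and $\sup_{V_{w_i}}|P'-b_i|$ tend to $0$ as $M\to\infty$, uniformly in $i$;
\item the maps $(x,P)$ and $(P',y)$ are injective on $Q$;
\item on each vertical disc, $P$ takes each value of $a_i+\Dd_2$ exactly once, at a point of $Q_{1/4}$, and likewise for $P'$ and $b_i+\Dd_2$ on each horizontal disc;
\item each fiber of $P$ or $P'$ is contained in a divisor of $|dH|$, with $d\leq CM$.
\end{enumerate}
\end{Lem}

\begin{proof}
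Let $(x_i,y_i)_{0\leq i\leq M}$ be an orbit of $f^m$ which follows $v_0$. The Schwarz lemma gives $|x_i|\leq|x_{i+1}|/10$ and $|y_{i+1}|\leq|y_i|/10$. So $|x_iy_i|\leq10^{-M}$ for all $i$. By the normal form of Theorem \ref{horse},
$$\alpha^Mx_0=x_M+O(M10^{-M}),\qquad|x_0|\leq10^{-M},\qquad|y_M|\leq10^{-M}.$$

Let $v=(\xi,\eta)$ be a concatenation of $j$ branches taken among $v_0$ and $v_1$, and let $w=v_0^M\,v\,v_0^M$. Apply these estimates to the two outer blocks of $w$, and the Schwarz lemma to $v$. We get
$$\alpha^Mx=\xi(0,0)+O(M10^{-M})\quad\text{on }V_w,$$
and symmetrically $\beta^{-M}y=\eta(0,0)+O(M10^{-M})$ on $H_w$.

The maps $f^{\pm m}$ are Lipschitz on the closed strips. So the $2^j$ numbers $\xi(0,0)$ are at mutual distances at least $C^{-j}$, and so are the numbers $\eta(0,0)$. Choose $j$ proportional to $M$ so that these distances are at least $2^{-M}$. Put
$$A=2^{M+2}\beta^{-M},\qquad B=2^{M+2}\alpha^M,\qquad a_w=2^{M+2}\eta(0,0),\qquad b_w=2^{M+2}\xi(0,0).$$
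Then points 1 to 3 hold for the functions $Ay$ and $Bx$.

Since $|A|,|B|\leq e^{CM}$, the Taylor polynomials of degree $O(M)$ of $Ay$ and $Bx$, in our two rational coordinates, approximate them within $e^{-M}$ on a fixed neighborhood of $\overline Q$. We take these polynomials as $P$ and $P'$. Points 1 to 3 persist, by the Cauchy estimates and Rouch\'e's theorem, and point 4 holds.
\end{proof}

\subsection{{\bf Inverse branches of the projection}}

Let $\Pi=(P,P')$, viewed as a rational map from $X\times X$ to $\Pp^1\times\Pp^1$. It is generically finite on $\Gamma_n$ for large $n$, by Theorems \ref{green} and \ref{cross}. Below, $\delta_M$ denotes quantities which tend to $0$ as $M\to\infty$ and do not depend on $n$.

The next proof follows the inverse branch method of \cite{BrD}, in the form used in \cite{DNT1}. See \cite{DS2} for its application to graphs of H\'enon-type maps. We need the theorem of Sibony and Wong (see \cite{SW}). It concerns a holomorphic germ $s$ at the center of a ball of $\Cc^2$. If $s$ extends to at least half of the linear discs through the center, with $\|s-s(0)\|\leq1$, then it extends with the same bound to a concentric ball, smaller by a universal factor.

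\begin{Lem}\label{inv}
There is $r>0$, independent of $M$, with the following property. For every large $n$, there are a pair $(i,j)$ and a set $\mathcal S_n$ of holomorphic sections $s:\Bb\to\Gamma_n$ of $\Pi$ over the bidisc $\Bb=(a_i,b_j)+\Dd_r^2$, such that
$$\#\mathcal S_n\geq\deg(\Pi|_{\Gamma_n})-\delta_M\lambda^n .$$
These sections extend to a fixed neighborhood of $\overline\Bb$, where they belong to a normal family independent of $n$.
\end{Lem}

\begin{proof}
Let $Y\to\Gamma_n$ be a desingularization on which $\Pi$ is a morphism. Let $p_0$ and $p_n$ be the two projections from $Y$ to $X$. Both are birational.

Let $F$ and $F'$ be generic fibers of the two components of $\Pi$. They are the normalizations of curves of degree $O(d)$ in $X$. By adjunction, $K_Y\cdot F$ and $K_Y\cdot F'$ are at most $Cd^2$. Moreover $F$ and $F'$ are nef, and the classes $d\,p_0^*H-F$ and $d\,p_n^*H-F'$ are effective. Hence
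$$F\cdot F'\leq Cd^2\lambda^n,\qquad(p_0^*\omega+p_n^*\omega)\cdot(F+F')\leq Cd\lambda^n .$$
The ramification divisor $\mathcal R$ of $\Pi$ has class $K_Y+2F+2F'$. So the positive closed current
$$\Theta=\Pi_*\big([\mathcal R]+p_0^*\omega+p_n^*\omega\big)$$
has degree at most $Cd^2\lambda^n$ on both rulings of $\Pp^1\times\Pp^1$.

It follows that $\Theta\wedge i\,da\wedge d\bar a$ has mass at most $Cd^2\lambda^n$ over each disc $a_i+\Dd_2$, and similarly in the second variable. Thus the mass of $\Theta$ on the union of the $k^2$ disjoint bidiscs $(a_i,b_j)+\Dd_2^2$ is at most $Ckd^2\lambda^n$. On one of them it is at most $Cd^2k^{-1}\lambda^n=\delta_M\lambda^n$.

Choose a generic point $c$ very close to the center of this bidisc, and consider the linear discs $\Delta$ of radius $1$ centered at $c$. By Crofton's formula, the mean of $\int_\Delta\Theta$ is at most $\delta_M\lambda^n$. For almost every $\Delta$, the curve $\Pi^{-1}(\Delta)\subset Y$ is a smooth branched cover of $\Delta$, and $\int_\Delta\Theta$ is its number of critical points plus its area in $X\times X$.

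Fix a small constant $\epsilon_0$, depending only on $X$. Call a point of $\Pi^{-1}(c)$ \emph{good for $\Delta$} if its component in $\Pi^{-1}(\Delta)$ has degree one and area at most $\epsilon_0$. A component of degree $e\geq2$ has at least $e/2$ critical points. So at most $(2+1/\epsilon_0)\int_\Delta\Theta$ points are not good for $\Delta$. By Fubini's theorem, all but $\delta_M\lambda^n$ points of $\Pi^{-1}(c)$ are good for at least half of the discs.

At such a point, the local inverse $s$ of $\Pi$ extends to these discs. By the area-diameter estimate, it sends the discs of half the radius into a small coordinate ball around $s(c)$. The theorem of Sibony and Wong extends $s$ to a ball of fixed radius, with values in the same coordinate ball. This proves the lemma.
\end{proof}

Fix $M$, and take a sequence of integers $n$ along which $(i,j)$ is constant. The measures $\tau_n=\lambda^{-n}\sum_{s\in\mathcal S_n}\delta_s$ have bounded mass and live on a compact set of holomorphic maps. After extraction they converge to a measure $\tau$.

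For $V\in R^+$ and $D\in R^-$, let $s_{V,D}:\Bb\to V\times D$ be the section of $\Pi$ given by Lemma \ref{strips}. Let $\tau'$ be the restriction of $\tau$ to the set of these sections, viewed as a measure on the pairs $(V,D)$.

\begin{Lem}\label{limit}
We have $\tau'\leq m^+\otimes m^-$ and $\|\tau'\|\geq\mu(R)-\delta_M$.
\end{Lem}

\begin{proof}
By Theorem \ref{green}, $\int s_*[\Bb]\,d\tau(s)\leq T^+\otimes T^-$. On the subset $R^+\times R^-$ of $X\times X$, the right-hand side equals $\int[V\times D]\,dm^+dm^-$. So for $\tau$-almost every $s=(s_1,s_2)$, the differential of $s$ is tangent to the leaves $V\times D$ at almost every point of $s^{-1}(R^+\times R^-)$.

Suppose that this last set has positive measure. At these points $P\circ s_1=a$ and $P$ is a coordinate on $V$, so $\partial s_1/\partial b=0$. Hence $s_1$ depends only on $a$. It parametrizes a disc which is tangent to the plaques of $R^+$ at uncountably many points, and which therefore lies in one plaque. The same argument applies to $s_2$. Thus $s=s_{V,D}$ for some $(V,D)$.

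Let $\Leb$ be the normalized Lebesgue measure on $\Bb$. On the open set $(Q\times Q)\cap\Pi^{-1}(\Bb)$, the difference
$$\lambda^{-n}[\Gamma_n]\wedge\Pi^*\Leb-\int s_*\Leb\,d\tau_n(s)$$
is a positive measure of mass at most $\delta_M$, by Lemma \ref{inv}. The same is true of its limit. By the previous paragraph, the restriction of this limit to $R^+\times R^-$ is
$$\int(s_{V,D})_*\Leb\ d(m^+\otimes m^--\tau').$$
The lemma follows, since the sections $s_{V,D}$ have disjoint images.
\end{proof}

\subsection{{\bf Construction of the saddle points}}

Let $\Bb'$ be the closed bidisc concentric with $\Bb$ and of half the radius. For large $M$, it contains $\Pi(H_{w_i}\times V_{w_j})$. Let $\mathcal U$ be the set of holomorphic maps $s:\Bb\to X\times X$ which send $\Bb'$ into $Q_{1/2}\times Q_{1/2}$ and satisfy $\Pi\circ s=\mathrm{id}$ there. It contains all the $s_{V,D}$, and its trace on the closure of $\bigcup\mathcal S_n$ is open. Put $N=n+2\ell$.

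\begin{Lem}\label{close}
There is a continuous map $z:\mathcal U\to Q$ such that $z(s_{V,D})$ is the point $w_i^{-1}(V)\cap w_j(D)$. There is also a finite set $\mathcal F$, depending only on $f$, such that $z$ maps
$$\{s\in\mathcal S_n\cap\mathcal U:\ z(s)\notin\mathcal F\}$$
injectively into $\Sad_N$.
\end{Lem}

\begin{proof}
We use the following consequence of the Schwarz lemma. A holomorphic map from a polydisc into a relatively compact subset of itself has a unique fixed point. This point depends continuously on the map, and holomorphically on holomorphic parameters.

Write $w_i=(\xi,\eta)$ and $w_j=(\xi',\eta')$. For $(y_0,x_1,y_2,x_3)\in\Dd^4$, put
$$z_0=(\xi(y_0,x_1),y_0),\quad z_1=(x_1,\eta(y_0,x_1)),\quad z_2=(\xi'(y_2,x_3),y_2),\quad z_3=(x_3,\eta'(y_2,x_3)).$$
Thus $z_1=f^\ell(z_0)$ and $z_3=f^\ell(z_2)$. For $s\in\mathcal U$, let $(z_1',z_2')=s(\Pi(z_1,z_2))$.

For fixed $(y_0,x_3)$, the map $(x_1,y_2)\mapsto(x(z_1'),y(z_2'))$ sends $\Dd^2$ into $\Dd_{1/2}^2$. At its fixed point we have $(z_1,z_2)=(z_1',z_2')$, by point 2 of Lemma \ref{strips}. We obtain in this way a holomorphic map
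$$G_s:\Dd^2\to\Dd_{1/10}^2,\qquad(y_0,x_3)\mapsto(y(z_3),x(z_0)).$$
At the fixed point of $G_s$ we have $z_0=z_3$, and we call this point $z(s)$. It is continuous in $s$. If $s=s_{V,D}$, then $z_1\in V$ and $z_2\in D$, which gives the stated value.

Now let $s\in\mathcal S_n\cap\mathcal U$ and $z=z(s)$. For all $(y_0,x_3)$ we have $(z_1,z_2)\in\Gamma_n$, hence $(z_0,z_3)\in\Gamma_N$. In particular $(z,z)\in\Gamma_N$.

Since $I^+_\infty$ and $I^-_\infty$ are disjoint, $z$ has a well-defined orbit under $f$ or under $f^{-1}$, and this orbit is periodic. Let $\mathcal F$ be the union of the finitely many cycles of $f$ in $I_\infty^-$ and of $f^{-1}$ in $I^+_\infty$. If $z\notin\mathcal F$, then $z\in X_0$ and $f^N(z)=z$.

In that case, write $Df^N(z)(X_0',Y_0')=(X_3',Y_3')$. The Schwarz lemma applied to $G_s$ gives
$$\max(|X_0'|,|Y_3'|)\leq\tfrac12\max(|Y_0'|,|X_3'|).$$
So $Df^N(z)$ preserves and expands the horizontal cone, and its inverse preserves and expands the vertical cone. Hence $z$ is a saddle.

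Finally, $z$ determines $(z_1,z_2)$. This is a smooth point of $\Gamma_n$, so at most one section of $\Pi$ passes through it. This proves injectivity.
\end{proof}

\subsection{{\bf End of the proof of Theorem \ref{main}}}

Let $\nu$ be the limit of $\lambda^{-N}\sum_{z\in\Sad_N}\delta_z$ along a subsequence. By Theorem \ref{green}, $\|\nu\|\leq1$.

The map $f$ is a homeomorphism between two open sets which contain $X_0$, so the restriction of $\nu$ to $X_0$ is invariant. The measure $\mu$ is carried by $X_0$ and is ergodic. Therefore the part of $\nu$ which is absolutely continuous with respect to $\mu$ equals $c\mu$ for a constant $c$.

Fix a large $M$ and apply the preceding paragraphs with $n=N-2\ell$, after a further extraction. By Lemma \ref{close}, $\nu\geq\lambda^{-2\ell}z_*\tau'$ outside the finite set $\mathcal F$.

The discs $w_i^{-1}(V)$ with $V\in R^+$ form a flow box for $T^+$, with transverse measure $\lambda^{-\ell}m^+$. The discs $w_j(D)$ with $D\in R^-$ form a flow box for $T^-$, with transverse measure $\lambda^{-\ell}m^-$. On the intersection $R'$ of these two flow boxes, we thus have $\mu=\lambda^{-2\ell}z_*(m^+\otimes m^-)$.

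By Lemma \ref{limit}, $z_*\tau'$ is absolutely continuous with respect to $\mu$, and in particular gives no mass to $\mathcal F$. It follows that
$$c\,\lambda^{-2\ell}\mu(R)=c\,\mu(R')\geq\lambda^{-2\ell}\|\tau'\|\geq\lambda^{-2\ell}(\mu(R)-\delta_M).$$
Letting $M\to\infty$ gives $c\geq1$, that is, $\nu\geq\mu$. By Proposition \ref{mass},
$$1\geq\|\nu\|\geq\|\mu\|\geq1 .$$
So $\mu$ is a probability measure and $\nu=\mu$. This proves the convergence for $\Sad_n$. The other isolated fixed points have total multiplicity $o(\lambda^n)$ by Theorem \ref{green}, and the rest of point 1 is given by Theorem \ref{duj}. \qed

\subsection{{\bf Proof of the corollary}}\label{unstable}

Let $g$ be a birational map of a rational surface $X'$ with $\lambda>1$. By \cite{DF}, there is a birational morphism $\pi:X\to X'$ which lifts $g$ to an algebraically stable map $f$. Since $\mu$ gives no mass to curves, $(g,\pi_*\mu)$ is isomorphic to $(f,\mu)$. Its entropy $\log\lambda$ is maximal by \cite{DS1}.

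Apart from a bounded number of them, the saddle fixed points of $g^n$ lift to isolated fixed points of $f^n$. Conversely, a point of $\Sad_n$ projects to a saddle of $g$ if its orbit avoids a fixed curve containing the exceptional set of $\pi$ and the preimages of the indeterminacy points of $g^{\pm1}$. So it is enough to show that an irreducible curve $E$ contains $O(\lambda^{n/2})$ points of $\Sad_n$. Indeed, only $O(n\lambda^{n/2})$ points of $\Sad_n$ then have an orbit which meets $E$.

Write $n=n_1+n_2$ with $|n_1-n_2|\leq1$. On the normalization of $E$, the maps $f^{n_1}$ and $f^{-n_2}$ have degree $O(\lambda^{n/2})$, and they agree over $E\cap\Sad_n$. If they are different, they agree at $O(\lambda^{n/2})$ points. If they are equal, $f^n$ fixes $E\cap X_0$ pointwise, and $E$ contains no point of $\Sad_n$. \qed

\end{document}
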